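# The conjugacy problem for hyperbolic elements of Out(F_n) in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An element of Out(F_n) is *atoroidal*, or *hyperbolic*, if no positive power of it fixes a nontrivial conjugacy class. For each fixed n, we decide conjugacy of atoroidal elements, reducible or not, in time polynomial in the lengths of the images of a basis. The algorithm also returns a conjugator and generators for the centralizer, as compressed words.

## 1. Introduction

The conjugacy problem for Out(F_n) asks for an algorithm that tells whether two given elements are conjugate. The published solutions treat special classes; see [AGHW] for a recent account.

For fully irreducible elements there are algorithms of Sela [Se], Los [Los] and Lustig [Lu]. Dahmani [Da] treated all atoroidal elements. These are exactly the elements with word hyperbolic mapping torus [BF, Br], and his algorithm calls on the isomorphism problem for hyperbolic groups.

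For polynomial growth, the linear case is due to Cohen–Lustig [CL] and Krstić–Lustig–Vogtmann [KLV], and the unipotent case to Feighn–Handel [FH1]. Dahmani and Touikan [DT] reduce the general problem to questions about polynomially growing mapping tori. Further cases appear in [DFMT, Ba].

We know of no published complexity bound for the algorithms of [Se, Los, Lu, Da]. The closest quantitative result is that of Kapovich and Bell [KB]. In fixed rank, they run the Bestvina–Handel algorithm and detect full irreducibility in polynomial time. We use their input model. Elements φ, ψ are given by the images of a basis under representatives Φ, Ψ, and N is the total length of these words.

**Theorem 1.1.** *Fix n. There is an algorithm, running in time polynomial in N, that takes φ, ψ ∈ Out(F_n) with φ atoroidal and decides whether they are conjugate. If they are, it outputs a conjugator and a generating set for the centralizer of φ, as compressed words.*

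**Corollary 1.2.** *For fixed n, conjugacy of Φ, Ψ ∈ Aut(F_n), with Φ atoroidal, is decidable in polynomial time.*

**Corollary 1.3.** *For fixed n, isomorphism of hyperbolic groups F_n ⋊ ℤ with first Betti number one is decidable in polynomial time.*

**Remark 1.4.** This falls short of a polynomial-time solution for all of Out(F_n). Elements with periodic conjugacy classes, including those of [FH1], are not covered. The degree of the polynomial depends on n, and N may be exponential in the word length of φ.

Four observations drive the proof.

- Paths in lower strata can be very long, so we store them as compressed words, following Schleimer [Sc]. Geometric estimates may then lose a factor 2^{poly(N)}, provided that every *number of iterations* stays polynomial.
- Lengths flare after polynomially many iterations (Proposition 5.2). This is a quantitative form of Brinkmann's argument [Br]; see also [BFH, DL].
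- On an exponential stratum, a conjugator is determined by polynomially many choices and a shift along an eigenray (Proposition 7.2). Shifts play the role of the offsets in [FH1].
- If the shifts of different strata are far apart, a ping-pong argument splits the group, and twisting along the splitting brings them together (Section 8). This is an effective relative of the shortening argument [RS] and of disintegration [FH2].

## 2. The algorithm

The *norm* of θ ∈ Out(F_n) is the least, over its representatives, of the maximal length of the image of a basis element. A *conjugator* is a θ with θφθ⁻¹ = ψ. The logical structure is

Theorem 1.1 ⟸ Propositions 2.1 and 2.2.

**Proposition 2.1.** *There is a polynomial B(N) with the following property. If φ and ψ are atoroidal and conjugate, some conjugator has norm at most 2^{B(N)}. The centralizer of φ is generated by elements of norm at most 2^{B(N)}.*

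**Proposition 2.2.** *There is an algorithm that takes φ, ψ and B, runs in time polynomial in N + B, and outputs a list of compressed endomorphisms. If φ and ψ are atoroidal, every conjugator of norm at most 2^B is represented on the list.*

*Proof of Theorem 1.1 (assuming Propositions 2.1 and 2.2).* Choose a polynomial B so that 2^B bounds the norms in Proposition 2.1 and those of the inverses (Fact 3.3). Produce the lists for (φ, ψ) and for (ψ, φ). Keep an entry Θ of the first list if some entry Θ′ of the second makes both ΘΘ′ and ΘΦΘ′Ψ⁻¹ inner. This is a polynomial-time test (Fact 3.1).

Every entry kept is a conjugator, whatever ψ is. If a conjugator exists, then ψ is atoroidal and some entry is kept. The same procedure for (φ, φ) gives generators of the centralizer. ∎

*Proof of Corollary 1.3.* The fiber is characteristic, so the mapping tori are isomorphic if and only if φ is conjugate to ψ^{±1}. The inverse Ψ⁻¹ has polynomial length by Fact 3.3. ∎

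Sections 4–7 supply the tools for both propositions, which are proved in Sections 8 and 9. From now on φ and ψ are atoroidal. On other inputs, and after wrong guesses, a computation is abandoned when it fails or exceeds its time bound.

## 3. Background

### 3.1 Standard notation

Write F = F_n. A quantity is

- *bounded* if it is at most a function of n;
- *polynomial* if it is at most a polynomial in N depending only on n;
- *small* if it is at most 2 to a polynomial.

When a parameter B or a compressed input is present, N is replaced by N + B or by N plus the input size, unless we say otherwise. A product of polynomially many small numbers is small.

Let G = F ⋊_Φ ⟨t⟩ and G′ = F ⋊_Ψ ⟨t′⟩. The image of an element in ℤ is its *height*. Conjugators correspond to height-preserving isomorphisms θ: G → G′, modulo conjugation by F.

Since φ is atoroidal, the centralizer of an element of nonzero height meets F trivially, and so embeds in ℤ. In particular, *commuting elements of the same nonzero height are equal.*

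### 3.2 Quoted results

A *compressed word* is a word given by a straight-line program. Its length is small. Composing substitutions adds their compressed sizes.

**Fact 3.1** ([Sc, Li, Loh]). *The following can be done in polynomial time for compressed edge paths in a finite graph:*

- *tighten, compare, and extract subpaths;*
- *count and locate the edges from a given set;*
- *find the first occurrence of one path in another.*

*One can also decide in polynomial time whether a compressed endomorphism of F is inner, and find the conjugating element.*

Nielsen reduction gives compressed words for Φ⁻¹ and Ψ⁻¹ in polynomial time.

**Fact 3.2** ([GJLL, Theorem 1 and Proposition I.1]). *An automorphism of F with trivial fixed subgroup fixes at most 4n points of ∂F.*

**Fact 3.3** ([AB, LSV]). *There is a bounded c₀ such that, in ranks between 2 and n, the inverse of an outer automorphism of norm R has norm at most (2R)^{c₀}.*

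After increasing c₀, the same holds for automorphisms β. Indeed, write β⁻¹ = i_δβ₀, where β₀ has controlled norm. The inner automorphism ββ₀ bounds the length of β(δ), and δ = β₀(β(δ)).

We use the following consequence. Let a free group of rank between 2 and n act freely on a simplicial tree, with its basis moving a vertex p at most R. Then

(3.1) every element γ has word length at most (2R)^{c₀} d(p, γp).

To see this, compare the given basis with one dual to a spanning tree in the quotient of the convex hull of the orbit of p.

**Fact 3.4** (bounded cancellation; [BFH, Lemma 3.1], [Ho, Section 3]). *Let h be an equivariant Lipschitz map between minimal simplicial metric trees with trivial edge stabilizers and the same elliptic subgroups. Then h maps a geodesic to within Lip(h)·vol of the geodesic joining the images of its endpoints. Here vol is the volume of the quotient of the source.*

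## 4. Hierarchies

**Definition 4.1.** A *hierarchy* for φ consists of:

- an integer K ≥ 1 and a marked graph Z;
- a homotopy equivalence f: Z → Z that represents φ^K and takes vertices to vertices;
- a family of connected core subgraphs, including Z and pairwise nested or disjoint, each mapped to itself by f as a homotopy equivalence.

These data must satisfy the condition below.

An *anchor* is an element of G of height K. Anchors act on the universal cover Z̃ as the lifts of f. A *piece* C is a component of the preimage in Z̃ of a member of the family. Its stabilizer in F is F_C. The *anchors of C* are the anchors that preserve it, and they generate a group G_C containing F_C.

The *children* of C are the maximal pieces properly contained in it. Collapsing them to vertices gives a tree S_C, whose edges are the *top edges*. The other points of S_C are *free*. We let anchors act on S_C linearly on edges.

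We require that S_C be a nontrivial minimal F_C-tree with no free vertex of valence two, and that one of the following hold for each anchor a of C.

- C is *neutral*: a is an isometry of S_C preserving each orbit of oriented edges.
- C is *expanding*: a is a train track map of S_C. Each a(e) contains four translates of every edge, and four translates of e crossed positively. The orbit of every direction in the image of Da is preserved by a.

Each S_C has at most 3n orbits of edges.

**Proposition 4.2.** *A hierarchy can be computed in polynomial time. The integer K is bounded, each a(e) has polynomially many top edges, and f, the marking and its inverse are given by compressed words.*

*Proof.* We use the Bestvina–Handel algorithm [BH, Section 1] for graphs of groups with trivial edge groups [CT, Ly]. It proceeds in rounds.

A round starts with an irreducible representative that is not a train track map. It subdivides, folds along the orbit of an illegal turn, tightens, collapses invariant forests, and removes free vertices of valence at most two. It ends in one of two ways: with an irreducible representative of smaller Perron–Frobenius eigenvalue, or with an invariant subgraph giving a proper invariant free factor system larger than that of the vertex groups.

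The derivative is injective on each orbit of directions. Hence an illegal turn degenerates as soon as the orbits of its two directions merge, which takes boundedly many iterates. So a round has boundedly many moves.

An irreducible k × k nonnegative integer matrix with eigenvalue λ has entries at most λ^k. As in Bell's appendix to [KB], there are therefore polynomially many rounds, and edge images always cross polynomially many edges.

It remains to store the vertex group elements that occur in edge images. Each new one is a product of polynomially many old ones, their inverses, and their images under the fixed maps between vertex groups. We keep a compressed word for the image of each such element under every iterate up to the total number of moves. Each move then adds polynomially many productions. The changes of marking, in both directions, are substitutions built from the same elements. Tightening uses Fact 3.1.

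Start with the rose. If a larger invariant system appears, pass to a bounded power preserving its components. Treat each component relative to the old vertex groups, and then treat the whole group relative to the new system. Do the same if a train track matrix with λ > 1 is imprimitive, since a bounded power is then reducible. Chains of free factor systems have bounded length, so this happens boundedly often.

In the end each matrix is a permutation or is primitive, and a bounded power has the required properties. Assemble Z from the bottom up, attaching top edges to the graphs already built for the vertex groups. ∎

**Notation 4.3.** Fix such hierarchies for φ and ψ with the same K, using primes for ψ. Give Z̃ the edge metric d. Anchors are quasi-isometries of Z̃ with small constants. So they preserve geodesics, medians, and projections to pieces, up to small errors.

In a neutral S_C, edges have length 1. In an expanding S_C, use Perron–Frobenius lengths with minimum 1. Then λ ≥ 4 and all edges have length at most λ. Let b ≥ 1 be a polynomial integer that is a bounded cancellation constant for all the anchors on all the trees, and put κ = 2b. Then

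(4.1) a legal segment of length s ≥ κ in a geodesic yields a legal segment of length at least 2s in the tightened image.

A geodesic of S_C lifts to a geodesic of C. Its *label* at a vertex is the length of the part of the lift in the corresponding child. The label at a free vertex is zero.

A *germ* is a direction ν in S_C fixed by an anchor of C. In the neutral case we only consider germs at vertices. The anchor is unique, and we call it a_ν. There are polynomially many orbits of germs, and representatives can be listed.

In the expanding case, iterating a_ν on ν gives a legal ray, the *eigenray* of ν. A *tile* is a path a(e), where e is a top edge and a is an anchor of C. Its two end directions are germs.

**Lemma 4.4.**
1. *If C is neutral, an anchor fixes at most 3n edges of S_C.*
2. *Let C be expanding and let h be a product of anchors of C. Consider fixed points of h, each with a fixed direction, such that the segment between any two has two illegal turns in its interior. There are at most 4n of them.*

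*Proof.* (1) If e and γe are both fixed, then γ commutes with the anchor, so γ = 1.

(2) Each fixed direction generates a legal ray whose end is fixed by h. If two of these rays had the same end, the segment between their origins would have at most one illegal turn. Now apply Fact 3.2. ∎

## 5. Flaring

**Definition 5.1.** The *size* of a tuple of anchors (a₁, …, a_k) is 1 + min_x max_i d(x, a_i x).

Up to small factors, this is the least total length of the F-parts of the a_i, over all simultaneous F-conjugates. So conjugation by t changes it by at most a small factor.

The *shift* Σ conjugates a tuple by an anchor. On F-conjugacy classes of tuples it does not depend on that anchor, and it commutes with every height-preserving isomorphism θ.

A *track with error η ≥ 1* for an anchor a is a sequence of vertices with d(ax_j, x_{j+1}) ≤ η.

**Proposition 5.2.** *There are a polynomial m and a small Θ with the following property. Let x_j, y_j, for 0 ≤ j ≤ J, be tracks in a piece C with error η, for an anchor of C. Then d_j = d(x_j, y_j) satisfies*

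d_j ≤ Θ(η + 2^{−j/m} d₀ + 2^{−(J−j)/m} d_J).

The proof is by induction on C, and uses the following consequences for the children.

**Corollary 5.3.** *Assume the proposition for C.*
1. *Two vertices of C moved at most η by the same anchor of C are within a small multiple of η of each other.*
2. *Let a ≠ a′ be anchors of C. If (a, a′) and Σ^k(a, a′) have size at most 2^B, then |k| is polynomial.*
3. *Take two pairs of tracks with small errors. Suppose the first pair is within 2^B at time j₀, and the second is within 2^B at time j₁. Let j lie between j₀ and j₁, more than a suitable polynomial away from both. Then the two geodesics overlap at time j in length at most Θ₂. Here Θ₂ is small and independent of B.*

*Proof.* For (1), use constant tracks and let J be large.

For (2), put w = a′a⁻¹ ≠ 1. Apply the proposition to the orbits of x and w^p x, divide by p, and let p → ∞. The translation lengths of the shifts of w then satisfy the inequality without the term η. They are small at times 0 and k, and at least 1 halfway between. This bounds |k|.

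For (3), the length of the overlap is the distance between two medians. These medians form tracks with small error, and their distance is at most 2^B at times j₀ and j₁. ∎

### 5.1 Blocks

A *corner* of a geodesic in S_C is an illegal turn if C is expanding, and any turn if C is neutral. A *run* is a maximal subpath without corners.

A sequence of edge paths γ_j is *descending* if γ_{j+1} is a subpath of the tightened image of γ_j under a fixed anchor a. Write I_j for the number of corners of γ_j.

Tightening leaves a subpath of the image of each run. So each corner of γ_{j+1} lies at the terminal end of what is left of some run of γ_j. Its *parent* is the corner that ends that run. The parent map is injective and preserves order. If two consecutive corners are both parents, the run between their children lies in the image of the run between them.

Put c = 20n. A *block* consists of c + 1 consecutive corners and the c runs between them. It *survives* m₀ steps if each of its corners has a descendant m₀ steps later. Take ⌊I_j/(c+1)⌋ disjoint blocks. If at most X of them survive m₀ steps, then

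(5.1) I_{j+m₀} ≤ I_j − ⌊I_j/(c+1)⌋ + X.

**Lemma 5.4.** *Assume Proposition 5.2 for the children of C. Given B, there is a polynomial m₀ with the following property. A block that survives m₀ steps has, at some time during those steps, a run of length at least κ or a label at least 2^B.*

*Proof.* Suppose that all runs and labels stay below these bounds.

Consider a turn formed by germs ν and ν′. The size of (a_ν, a_ν′) is at most a small multiple of one plus its label, and passing to the image turn shifts this pair. By Corollary 5.3(2) for the child, there is a polynomial A such that

(∗) if the label stays below 2^B for A steps, then a_ν = a_ν′.

At a free vertex this equality is automatic.

If C is neutral, (∗) shows that one anchor fixes all c edges of the block. This contradicts Lemma 4.4(1).

Now let C be expanding. Trace a turn inside a run back A + 1 steps. There are two possibilities.

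- It is the image, under an iterate of order at most A + 1, of a turn crossed by a tile. This gives polynomially many orbits of turns.
- It has a turn as ancestor at every step. After one step both directions are germs, so (∗) applies. Given ν and the orbit of ν′, at most one ν′ has a_ν′ = a_ν. This gives boundedly many orbits.

There are also only boundedly many orbits of illegal turns, because Da is injective on each orbit of directions.

Choose A′ least with λ^{A′} ≥ κ. After time A + A′ + 1, each run lies in the a^{A′}-image of an edge, or of two edges meeting at one of the turns just counted. These images have polynomial length. Since F_C acts freely on edges and c is bounded, the block then belongs to one of polynomially many orbits.

If m₀ is large enough, the same orbit occurs twice. So there is a product h of anchors such that every run s of the block satisfies s ⊂ h(s), with orientation preserved. Each run then contains a fixed point of h with a fixed direction. Taking every fourth run contradicts Lemma 4.4(2). ∎

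### 5.2 Proof of Proposition 5.2

We first find a polynomial M and a small Θ₀ such that true orbits x_j = a^j x and y_j = a^j y satisfy

(5.2) d_M ≤ (d₀ + d_{2M})/4 + Θ₀.

Let D = d₀ + d_{2M}, and let γ_j be the image of [x_j, y_j] in S_C. Below, ε denotes a bound of the form (small)·2^{−M/poly}, where neither the small factor nor the polynomial depends on M.

For a child v, the projections of x_j and y_j to a^j(v) form tracks with small error, once they are translated back to v. Their distance is the label of γ_j at a^j(v). Apply the induction hypothesis and sum over v. We get a small Θ₁, independent of M, such that for M/2 ≤ j ≤ M the total excess of the labels over Θ₁ is at most εD.

By (4.1), at these times the runs of length at least κ also have total length at most εD.

Apply Lemma 5.4 with 2^B ≥ Θ₁ + 1. For M/2 ≤ j ≤ M − m₀, inequality (5.1) holds with X = 2(m₀ + 1)εD. Since I_j ≤ D, iterating gives I_M ≤ c + 1 + εD, for a new ε.

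So γ_M has at most κ(I_M + 1) + εD edges. Adding in the labels gives d_M ≤ Θ₀ + εD. A polynomial M makes ε ≤ 1/4, which proves (5.2).

Over 2M steps, a track stays within a small multiple of η of a true orbit. Hence tracks satisfy

d_{i+M} ≤ (d_i + d_{i+2M})/4 + Θ′η,

with Θ′ small. Fix a residue i modulo M and put u_k = d_{i+kM} − 2Θ′η. Then u_k ≤ (u_{k−1} + u_{k+1})/4. By the maximum principle, the positive part of u_k decays at least like 2^{−k} from each end. Fewer than M steps change d_j by at most a small factor and a small multiple of η. This proves the proposition with m = M. ∎

### 5.3 Centers

An anchor is *centered* if it has small size. We then choose a vertex p(a) that it moves a small distance, equivariantly under F. By Corollary 5.3(1):

- g·p(a) is a small distance from p(gag⁻¹), for any anchor g;
- consequently j ↦ p(g^j a g^{−j}) is a track with small error;
- the size of a pair of centered anchors agrees with one plus the distance between their centers, up to a small factor.

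**Lemma 5.5.** *An anchor that preserves two disjoint closed subsets of ∂F, each with at least two points, is centered.*

*Proof.* Let Y be the intersection of the two convex hulls in Z̃, or the bridge between them if they are disjoint. Then Y is a finite tree, and the anchor maps it into a small neighborhood of itself. The anchor followed by projection to Y has a fixed point. That point is moved a small distance. ∎

## 6. Conjugating anchors

This section solves a twisted conjugacy problem in polynomial time, for compressed input. Decidability is due to [BMMV]. The flow we use is that of Goldstein and Turner [GT].

Let a be an anchor of C. At each point y of S_C that is not fixed, the *flow* points toward a(y). Flow lines are geodesics. Each either ends at a fixed point or is a ray whose end is fixed by a.

Let U be a component of the complement of the fixed set. Each point of U has one outgoing direction, so any two flow lines in U merge. Let x be a fixed point in the closure of U. There are two cases.

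- The direction from x into U is not fixed. Then all flow lines of U end at x.
- That direction is fixed. Then C is expanding, and the eigenray of the direction is a flow line of U.

**Lemma 6.1.** *Given a, a vertex r₀ and B, one can compute in polynomial time the flow line from r₀, up to its end or until its lift to C has length at least 2^B.*

*Proof.* Let Λ bound the number of top edges in a tile. At a vertex r, let D be the number of edges of [r, ar].

- If D ≤ 4Λ + 4, cross one edge, stopping at the first fixed point if there is one.
- Otherwise advance ⌊D/(2Λ + 2)⌋ edges along [r, ar].

In the second case, each point passed has its image further along, so we remain on the flow line γ.

*Periods.* Order γ, and let π(r) be the projection of a(r) to γ. Then π(r) > r except at the end of γ. Call the segments [π^k r₀, π^{k+1} r₀] *periods*. Apply bounded cancellation to [r, πr], [r₀, πr] and [r₀, r′] respectively:

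- (a) If r ≤ r′ ≤ πr, then πr′ ≥ πr − b.
- (b) If r ≥ πr₀ and πr is not the end of γ, then a(r) is within b of γ.
- (c) If r′ ≥ r ≥ πr₀, then πr ≤ πr′ + b.

By (a), if the distance remaining in a period is s, a step covers at least max(1, (s − b)/poly). So polynomially many steps finish a period or pass length 2^B.

*Number of periods.* Let P be a large polynomial and put Q = 2P + 2 + (b + 1)(B + λ), where λ = 1 if C is neutral. Suppose that γ has more than Q + 2 periods, and that the first Q lift to a path of length less than 2^B.

Suppose there is a legal segment of length at least κ between πr₀ and π^{2P+1}r₀. By (b) and (c), it yields a legal segment of γ twice as long, at most b + 1 periods further on. Repeating this exceeds length 2^B within Q periods. So there is no such segment.

Now consider the descending sequence

γ_j = [π^{j+1}r₀, π^{j+1+P}r₀], 0 ≤ j ≤ P.

It has no run of length κ and no label of size 2^B. By Lemma 5.4, no block survives m₀ steps. Since I₀ < 2^B, inequality (5.1) gives I_P ≤ c when P is large enough. Then γ_P has length at most κ(c + 1) < P. This is a contradiction, because it has P periods.

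*Compressed sizes.* Write paths from a base point, untightened. Call an *atom* the image, under a polynomially bounded iterate of f, of a nonterminal in the programs for a, r₀ or f. Atoms have programs of polynomial size and depth.

Suppose r is the endpoint of a concatenation of k atoms. Then ar is the endpoint of a concatenation of k + 1 atoms. The next vertex lies on one of these two paths. We find it there by descending through the program, using Fact 3.1 at each level. It is then the endpoint of a concatenation of k + poly atoms. So sizes grow additively. ∎

**Lemma 6.2.** *Let a₁, a₂ be anchors of C, and let r₁, r₂ be vertices of C. Suppose δ ∈ F_C satisfies δa₂δ⁻¹ = a₁. Suppose also that the flow lines of a₁ from r₁ and from δr₂ are rays with the same end. Then δ can be computed from the a_i and r_i in polynomial time.*

*Proof.* Let ρ_i ⊂ C be the lifted flow line of a_i from r_i. By Corollary 5.3(1), d(r₁, δr₂) is at most a small number Λ. So ρ₁ and δρ₂ merge within distance Λ of their origins.

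Choose a small Λ₂, specified below. Let ω be the part of ρ₂ between positions Λ and Λ₂. As a word in the edges of Z, it occurs in ρ₁ at a position at most 2Λ. We claim that there is only one such occurrence. It is then found by Lemma 6.1 and Fact 3.1, and it determines δ.

If there were two, ω would lie on the axis of some w ∈ F with translation length at most 2Λ. The anchor a₂ fixes the end of ρ₂. So there is a small L such that a₂ maps position s to within L of a position between s/L − L and Ls + L. Increase L so that a₂ multiplies translation lengths by at most L.

Take a small Λ₁ much larger than L³Λ, and a small Λ₂ much larger than LΛ₁². The image of the segment between positions Λ₁ and Λ₁² then runs along ω. So the axes of w and a₂wa₂⁻¹ overlap for longer than the sum of their translation lengths, and therefore coincide. This gives a periodic conjugacy class, a contradiction. ∎

**Proposition 6.3.** *Given compressed anchors g₁, g₂ of C, one can decide in polynomial time whether δg₁δ⁻¹ = g₂ for some δ ∈ F_C, and find δ.*

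*Proof.* We use induction on C. We make boundedly many guesses, each among polynomially many options, and verify the result.

Suppose δ exists. Let r be the base vertex, and put r′ = δ⁻¹r. Any fixed point of g₁ in S_C lies under a vertex of C, or an edge at a vertex of C, that g₁ moves a small distance. For a child, take the projection of r. By Corollary 5.3(1), such a vertex is a small distance from r. So Lemma 6.1 tells us whether a flow line ends, and where.

To *locate* a point or germ is to write it as an explicit translate of a listed orbit representative.

Suppose first that we have located a fixed point x of g₁, and have also located δx. If x is free, this determines δ. Otherwise it reduces the search to a child, where induction applies.

Suppose that [r, r′] contains no fixed point. Then the flow lines from r and r′ merge. If they are rays, apply Lemma 6.2. If they end at x, we locate x using g₁ and δx using g₂.

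Otherwise let x₁, …, x_k be the fixed points on [r, r′]. In the neutral case take only the fixed vertices. In the expanding case, the two directions into each segment [x_i, x_{i+1}] are fixed, by the dichotomy before Lemma 6.1. Their eigenrays merge, and the segment contains an illegal turn. In both cases k is bounded, by Lemma 4.4. We locate the x_i in order.

- *The point x₁.* Either the flow line from r ends at x₁, or it merges with an eigenray at x₁. In the second case, guess the orbit of that germ and apply Lemma 6.2.
- *The germ at x_i pointing toward x_{i+1}.* Guess its orbit. If x_i is free, this locates it. Otherwise its anchor is g₁, and we locate it by induction in the child x_i.
- *The point x_{i+1}.* In the neutral case it is the other end of the edge. In the expanding case, guess the orbit of the germ at x_{i+1} pointing back, and apply Lemma 6.2 to the two eigenrays.

Finally, δx_k is the first fixed point of g₂ on [r, δr]. So it is located in the same way as x₁. ∎

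## 7. Returns

**Notation 7.1.** Let C be expanding. For each orbit of top edges choose an oriented representative e. Choose an anchor a such that e is the second positively crossed translate of e in a(e). Then a fixes an interior point of e, and ℓ = ⋃ a^j(e) is a legal line. Let R be its positive half.

Choose a translate e\* ≠ e of e in a(e) ∩ R. Let ν₁, ν₂ be the end germs of the tile a(e\*). The *triple of e* is (a, a_{ν₁}, a_{ν₂}). It has small size. Also a ≠ a_{ν_i}, since a has only one fixed point on ℓ.

Write a_{ν_i} = γ_i a, and let e_i be the edge of the tile that contains ν_i. Then e_i ⊂ γ_i a(e_i). So γ_i carries an edge of R ∩ a³(e) to another such edge.

**Proposition 7.2.** *From the hierarchy of ψ one can compute, in polynomial time, a list 𝓛 of triples of anchors of G′, each of small size, with the following property. For every conjugator θ, the θ-image of the triple of e has a shift that is F-conjugate to a member of 𝓛.*

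*Proof.* For each expanding piece of ψ and each orbit of germs ν in it, let α_ν be the initial segment of the eigenray of length 4κλ′⁵. Here λ′ is the expansion factor of the piece. List all triples (a_ν, δ₁a_ν, δ₂a_ν) in which each δ_i ∈ F carries an edge meeting α_ν to an edge meeting α_ν. There are polynomially many, and they have small size.

Fix θ and put a′ = θ(a). In this proof, O(1) may depend on θ and on both hierarchies, but not on j.

Choose a θ-equivariant quasi-isometry Z̃ → Z̃′. It matches ℓ with a line ℓ′ whose ends are fixed by a′, and each segment β of ℓ with a segment β′ of ℓ′. Up to O(1) at the ends, this matching respects concatenation and translation, and it takes a(β) to the tightened image a′(β′).

*Step 1: ℓ′ is a legal line in an expanding piece.* Let C′ be the smallest piece containing ℓ′. It is preserved by a′, and ℓ′ crosses a top edge of C′.

Let I(β) be the number of top edges of β′ if C′ is neutral, and the number of illegal turns of β′ if C′ is expanding. Then I(aβ) ≤ I(β) + O(1). So I(a^j e) grows at most linearly in j.

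On the other hand, a^j(e) contains at least 2^{j−i} translates of a^i(e) with disjoint interiors. If ℓ′ contained a single object counted by I, it would lie deep inside some (a^i e)′. Then I(a^j e) would grow exponentially.

Hence C′ is expanding and ℓ′ is legal. Translates of a^i(e) recur in both halves of ℓ, so ℓ′ is bi-infinite in S_{C′}. Therefore a′ maps ℓ′ onto itself as a dilation by λ′. The half R′ that corresponds to R is the eigenray of a germ ν with a_ν = a′.

*Step 2: overlaps at late times.* Let w_j be the length of (a^j e)′ in S_{C′}. Then w_j → ∞ and w_{j+1} = λ′w_j + O(1). The image of any edge contains a translate of e. So for any edge e₀ of ℓ, the segment (a^j e₀)′ has length at least w_j/λ′ − O(1).

Put δ_{i,j} = θ(a^j γ_i a^{−j}). By Notation 7.1, the rays R′ and δ_{i,j}R′ share a segment of length at least w_j/λ′ − O(1). It lies within distance λ′³w_j + O(1) of both origins.

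*Step 3: pulling back.* Suppose two legal segments meet in at most a point. Then their a′^p-images overlap in length at most κλ′^p. Indeed, if z separates the segments, bounded cancellation puts the overlap within b(1 + λ′ + ⋯ + λ′^{p−1}) of a′^p(z).

For large j, choose p with

λ′^p ≤ w_j/(2κλ′) < λ′^{p+1}.

Then a′^p(α_ν) has length greater than 2λ′³w_j. By Step 2, the paths a′^p(α_ν) and δ_{i,j}a′^p(α_ν) = a′^p(δ_{i,j−p}α_ν) overlap in length greater than κλ′^p. So α_ν and δ_{i,j−p}α_ν share a nondegenerate segment, for i = 1, 2. Thus the (j − p)-th shift of the θ-image of the triple is conjugate to a member of 𝓛. ∎

## 8. Proof of Proposition 2.1

Fix a conjugator θ. All bounds in this section are independent of θ.

**Lemma 8.1.** *If ν is an end germ of a tile, then a_ν and θ(a_ν) are centered.*

*Proof.* The anchor a_ν moves the initial point of the edge containing ν a small distance.

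In the expanding case, θ(a_ν) is centered by Proposition 7.2, because a shift of a single anchor is F-conjugate to it. In the neutral case, a_ν preserves the two sides of an edge. These give two disjoint infinite closed subsets of ∂F, and we apply Lemma 5.5 to their θ-images. ∎

### 8.1 Nets

A *net* for C is a connected F_C-invariant graph Γ whose vertices are anchors of C. It must have boundedly many orbits of vertices and of edges, and satisfy:

- **(N1)** The vertices are centered, and a ↦ p(a) is a quasi-isometry from Γ to C, with small constants.
- **(N2)** The θ-image of each vertex is centered. Each edge e, viewed as a pair of anchors, has a *time* k(e) ∈ ℤ such that Σ^{k(e)}θ(e) has small size.

In (N1) we take the centers in C, as we may by projecting. Times are constant on orbits. We do not assume any bound on them.

Let 𝒢 be the groupoid whose objects are the F_C-orbits of vertices and whose arrows are the F_C-orbits of ordered pairs of vertices. It is generated by the edges. By (N1), its relations follow from the closed edge paths of length at most some small number R₀. To see this, compare a closed path with its image in the tree C.

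The shift Σ is an automorphism of 𝒢 that fixes the objects. If C = Z̃ and the vertex set is invariant under conjugation by t, we call Γ *full*. In that case t also acts on 𝒢.

Let Q be a polynomial. By repeatedly merging, we can group the orbits of edges into *clusters* so that, for some polynomial Δ:

- times within one cluster differ by at most Δ;
- times in different clusters differ by more than Q(N + Δ).

Let 𝒢_i be the subgroupoid generated by the i-th cluster, and let k_i be a time occurring in that cluster.

**Lemma 8.2.** *If Q is large enough, 𝒢 is the free product of the 𝒢_i over their common objects. Each 𝒢_i is invariant under Σ, and also under t if Γ is full.*

*Proof.* Introduce auxiliary edges Σ^{±1}e, and also t^{±1}et^{∓1} if Γ is full. Assign them to the cluster of e. They have small size, and they have times within 1 of k(e). Increase R₀ so that the ends of each auxiliary edge are joined by a path in Γ of length less than R₀.

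*Claim.* Every nonempty closed path of at most R₀ edges, ordinary or auxiliary, has a nonempty closed subpath lying in one cluster.

Suppose the path meets at least two clusters. Call the earliest of them *early* and the others *late*. Cut the path into maximal early and late subpaths, called *syllables*. By induction on the number of clusters, it suffices to find a closed syllable. Suppose there is none.

Fix an anchor g of C. Represent a vertex a at time j by the point p(θ(g^j a g^{−j})) of Z̃′. These points form tracks with small error.

Take j in the middle of the gap after the early cluster. By Corollary 5.3(3), at time j an early edge and a late edge overlap in length at most Θ₂. So consecutive syllables overlap in length at most R₀²Θ₂.

Suppose a late syllable has length at most 3R₀²Θ₂ at time j. Choose a large polynomial J, with Q much larger than J. By Corollary 5.3(3), at time j + J the syllable overlaps each of its own edges in length at most Θ₂. Its geodesic is covered by theirs, so its length is then at most R₀Θ₂. Its endpoints are distinct anchors, so this contradicts Corollary 5.3(2). The same argument at time j − J applies to an early syllable.

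So at time j each syllable is longer than the sum of its overlaps with its neighbors. Such a path in a tree is not closed. This proves the claim.

By repeatedly deleting the subpaths given by the claim, each defining relation becomes a consequence of relations within clusters. So 𝒢 is the free product.

Apply the same deletions to an auxiliary edge followed by a path in Γ that closes it up. Eventually the deleted subpath contains the auxiliary edge. This expresses that edge as a product of edges of its own cluster, which proves invariance. ∎

Let τ_i act as Σ on 𝒢_i and as the identity on the other factors. These automorphisms commute with each other and with Σ. They commute with t if Γ is full.

Each τ_i lifts to a permutation of the vertices that normalizes G_C, or G if Γ is full. That group acts faithfully on the vertices, by Section 3.1. So τ_i induces a height-preserving automorphism of it. A vertex is the only anchor that fixes it, so this automorphism acts on the vertices by the given permutation.

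Put τ = ∏ τ_i^{k_i}. By (N2), θτ takes every edge to a pair of size 2^{poly(N+Δ)}. By (N1),

(8.1) the θτ-images of a standard basis of F_C move the center of θτ(a) at most 2^{poly(N+Δ)}.

Here a is a vertex of Γ near the base point, and a standard basis is one dual to a spanning tree of the quotient graph of C.

### 8.2 Attaching an anchor

**Lemma 8.3.** *Let Γ be a net for C. Let g be an anchor of C such that g and θ(g) are centered. Then either g is a vertex, or there is a vertex a′ such that (g, a′) has small size and has a time.*

*Proof.* Let 𝓑 be the Bass–Serre tree of the free product in Lemma 8.2. It has two kinds of vertices: the vertices of Γ, and the connected components of each cluster in Γ. Both g and τ act on 𝓑.

A *syllable* of a geodesic in 𝓑 is the pair of neighbors, on that geodesic, of a component vertex. If two anchors are at distance s in Γ, each syllable between them is a product of at most s edges of its cluster.

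Choose a vertex a whose center is a small distance from p(g). Then a, gag⁻¹ and g³ag⁻³ are at small distances from each other in Γ.

*Case 1: g is elliptic on 𝓑.* It fixes the midpoint of the geodesic from a to gag⁻¹. If the midpoint is an anchor, it commutes with g and so equals g.

Otherwise the geodesic has a syllable (a′, ga′g⁻¹), lying in some 𝒢_i. The pair (g, a′) has small size, because a′ is a small distance from a in Γ. At time k_i, the centers of the θ-images of a′ and ga′g⁻¹ are a small distance apart. The corresponding shift of θ(g) maps the first center near the second. So Σ^{k_i}θ(g, a′) has small size.

*Case 2: g is hyperbolic on 𝓑.* We derive a contradiction when Q is large. In this case, "controlled" means at most 2^{poly(N+Δ)}, for a polynomial independent of Q.

The geodesic from a to g³ag⁻³ contains two consecutive syllables u ∈ 𝒢_i and u′ ∈ 𝒢_{i′} of the axis of g. We have i ≠ i′. Both syllables are pairs of distinct anchors, of small size.

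Put g₁ = τ⁻¹(g). The anchor θτ(g₁) = θ(g) is centered. It preserves the minimal subtree of θτ(F_C) up to a small error. So it moves some point of that subtree a small distance. By (8.1), after conjugating g₁ in F_C, the anchor θτ(g₁) moves the center of θτ(a) a controlled distance.

Write g₁ = γa, with γ ∈ F_C. Then θτ(γ) also moves that center a controlled distance. By (8.1) and (3.1), γ has controlled word length. So a and g₁³ag₁⁻³ are a controlled distance apart in Γ.

The geodesic between them in 𝓑 contains a translate, by a power of g₁, of each pair of consecutive syllables on the axis of g₁. Powers of g₁ act on 𝒢 as powers of Σ. So for some j, both Σ^{j−k_i}u and Σ^{j−k_{i′}}u′ have controlled size.

By Corollary 5.3(2), |j − k_i| and |j − k_{i′}| are polynomial in N + Δ. This contradicts |k_i − k_{i′}| > Q(N + Δ). ∎

### 8.3 Chains of tiles

Fix an anchor a₀ of C. An edge path e₁…e_k in S_C gives a chain of tiles a₀(e₁), …, a₀(e_k). Where two consecutive tiles meet, one of two things happens.

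- The meeting point is free, and the anchors of their two germs are equal.
- The meeting point is a child, and both anchors are anchors of that child.

For γ in a standard basis of F_C, put γ\* = a₀γa₀⁻¹. A path of bounded length from a base vertex v₀ to γv₀ gives a bounded chain from a₀(v₀) to γ\*a₀(v₀). The γ\* form a basis of F_C, and the standard generators are compressed words in them.

**Lemma 8.4.** *Every piece has a net.*

*Proof.* We use induction on C. Take the F_C-translates of nets for the children. Add the anchors of the end germs of tiles. Join the two anchors of each tile by an edge if they are distinct. If such a germ is based at a child, attach its anchor to the net of that child, equivariantly, using Lemmas 8.1 and 8.3.

In the neutral case the two anchors of a tile are equal. In the expanding case the edge joining them has a time, by Proposition 7.2. So (N2) holds.

Chains of tiles show that the graph is connected. Its edges have small size. In the chain for γ\*, consecutive anchors at a child form a pair of small size, so they are joined by a path of small length in the net of that child. Hence the γ\*, and therefore the standard generators, move a base vertex a small distance in the graph. This gives (N1). ∎

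*Proof of Proposition 2.1.* Take a net for Z̃. Use Lemma 8.3 to attach the anchors t^i a t^{−i}, for 0 < i < K and for one vertex a from each orbit. The result is a full net.

So τ is a height-preserving automorphism of G, and θτ is a conjugator. It has small norm by (8.1).

Each τ_i takes edges to pairs of small size, so it has small norm too. When ψ = φ, the equation θ = (θτ)∏τ_i^{−k_i} writes an arbitrary element of the centralizer as a product of elements of small norm. ∎

## 9. Proof of Proposition 2.2

Compute the two hierarchies and the list 𝓛. Let θ be a conjugator of norm at most 2^B. We recover it from boundedly many guesses, each among polynomially many options. The output is the list of results over all guesses.

By Fact 3.3, θ has a representative for which the F-part of θ(t) is also small. So the θ-image of each triple from Notation 7.1 has small size.

By Proposition 7.2, some shift Σ^k of that image is conjugate to a member of 𝓛. The first two anchors of the triple are distinct, so |k| is polynomial by Corollary 5.3(2). For each triple, guess k and the member of 𝓛. We now know, up to F-conjugacy, the θ-image of the pair of anchors of every expanding tile.

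We next compute θ on G_C up to F-conjugacy, by induction on C. Call a *cell* either the group G_v of a child v, or the pair of anchors of an expanding tile. We know θ on each cell up to F-conjugacy.

Suppose we know θ(a) exactly for one anchor a in a cell. Then Proposition 6.3, applied in G′, finds the conjugating element. It is unique, so we know θ on that cell exactly.

Use the notation of Section 8.3. If C is neutral, take v₀ to be a child. One exists, since otherwise some anchor would commute with F_C. Let a be the anchor of the end germ of a tile at a₀(v₀). It lies in a cell, and we use that cell to normalize θ(a).

For each standard generator γ, the chain of tiles for γ\* gives a bounded sequence of cells leading from a to γ\*aγ\*⁻¹. Consecutive cells share an anchor, which we know as a compressed word. Passing along the sequence gives θ(γ\*aγ\*⁻¹). One more use of Proposition 6.3 gives θ(γ\*).

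Substitution now gives θ on the standard basis of F_C. Together with θ(a), this determines θ on G_C.

For C = Z̃ we obtain θ on F. There are boundedly many calls to polynomial-time procedures, so the total time is polynomial in N + B. ∎

*Proof of Corollary 1.2.* The automorphisms Φ and Ψ are conjugate if and only if some height-preserving isomorphism θ: G → G′ satisfies θ(t) = t′.

Given such a θ, also attach the anchor t^K to the net in the proof of Proposition 2.1. Then τ(t^K) is F-conjugate to t^K. So there is a conjugator of small norm that takes t^K to an F-conjugate of t′^K. By Section 3.1, it takes t to an F-conjugate of t′.

It therefore suffices to list the conjugators of small norm, as in Section 2, and to test this condition on each of them with Proposition 6.3. ∎
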